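\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\plog}{\mathrm{plog}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The Second Term for Bootstrap Percolation in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Infect each vertex of $[n]^d$ independently with probability $p$, and then repeatedly infect every vertex with at least $r$ infected neighbors. Balogh, Bollob\'as, Duminil-Copin, and Morris found the leading term of the critical probability for the infection to cover the grid. Uzzell bounded the second term from one side and conjectured that his bound has the right order. We prove this conjecture and determine the constant: for all $d\ge r\ge2$,
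\[
p_c([n]^d,r)=\Biggl(\frac{\lambda(d,r)}{\log_{(r-1)}(n)}-\frac{\lambda_2(d,r)\sqrt{\lambda(d,r)}+o(1)}{\bigl(\log_{(r-1)}(n)\bigr)^{3/2}}\Biggr)^{d-r+1}.
\]
Here $\lambda_2(d,r)$ is an explicit integral multiplied by the largest root of the matching polynomial of a cocktail party graph.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a graph and let $A$ be a set of its vertices, which we call infected. The \emph{$r$-neighbor bootstrap process}, due to Chalupa, Leath, and Reich~\cite{CLR}, enlarges the infected set by adding any vertex with at least $r$ infected neighbors, for as long as such a vertex exists. The final set is the \emph{closure} of $A$, and $A$ \emph{percolates} if its closure is $V(G)$. We put each vertex in $A$ independently with probability $p$. The \emph{critical probability} $p_c(G,r)$ is the least $p$ for which $A$ percolates with probability at least $1/2$.

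On $\Z^d$ the critical probability is always $0$ or $1$, by work of van Enter~\cite{vE} and Schonmann~\cite{Sch}. On the grid $[n]^d$, its order of magnitude was found by Aizenman and Lebowitz~\cite{AL} for $r=2$, and by Cerf and Cirillo~\cite{CC} and Cerf and Manzo~\cite{CM} for $3\le r\le d$. For $d=r=2$, Holroyd~\cite{Hol} identified the leading constant. The order of the next term was then settled by Gravner and Holroyd~\cite{GH} and by Hartarsky and Morris~\cite{HM}, the latter sharpening a bound of Gravner, Holroyd, and Morris~\cite{GHM}.

\begin{theorem}\label{thm:2D}
We have $p_c([n]^2,2)=\pi^2/(18\log n)-\Theta\bigl((\log n)^{-3/2}\bigr)$.
\end{theorem}

Hartarsky and Teixeira~\cite{HT} went further in two dimensions. They reduced the problem to the growth of a single rectangle and found the second-order constant for the related Frob\"ose model. They also stated a value for the two-neighbor model, with a proof given in part; see Remark~\ref{rem:HT}.

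The results in higher dimensions involve the functions
\[
\beta_k(u)=\tfrac12\Bigl(1-(1-u)^k+\sqrt{\bigl(1-(1-u)^k\bigr)^2+4u(1-u)^k}\Bigr)
\]
and $g_k(z)=-\log\beta_k(1-e^{-z})$, and the constant
\[
\lambda(d,r)=\int_0^\infty g_{r-1}\bigl(x^{d-r+1}\bigr)\,dx .
\]
Write $\log_{(j)}$ for the logarithm iterated $j$ times. Balogh, Bollob\'as, and Morris~\cite{BBM} and Balogh, Bollob\'as, Duminil-Copin, and Morris~\cite{BBDM} determined the first term in every case.

\begin{theorem}\label{thm:first}
If $d\ge r\ge2$, then
\[
p_c([n]^d,r)=\biggl(\frac{\lambda(d,r)+o(1)}{\log_{(r-1)}(n)}\biggr)^{d-r+1}.
\]
\end{theorem}

Uzzell~\cite{Uz} carried the upper bound of Theorem~\ref{thm:2D} over to this setting.

\begin{theorem}\label{thm:Uz}
If $d\ge r\ge2$, then for some $c_{d,r}>0$ and all large $n$,
\[
p_c([n]^d,r)\le\Biggl(\frac{\lambda(d,r)}{\log_{(r-1)}(n)}-\frac{c_{d,r}}{\bigl(\log_{(r-1)}(n)\bigr)^{3/2}}\Biggr)^{d-r+1}.
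\]
\end{theorem}

His constant is below $10^{-8}$. He conjectured~\cite[Conjecture~7.1]{Uz} that the reverse inequality holds with a larger constant. To our knowledge, Theorem~\ref{thm:first} has remained the best lower bound whenever $d\ge3$.

We prove the conjecture and find the best constant. Let $\theta_m$ be the largest root of the matching polynomial of the cocktail party graph, that is, of $K_{2m}$ with a perfect matching removed. For $m=2$ and $m=3$ the polynomials are $x^4-4x^2+2$ and $x^6-12x^4+30x^2-8$. With $v=e^{-z}$, $u=1-v$, and $\beta=\beta_k(u)$, put
\[
h_k(z)=\Biggl(-g_k'(z)+\biggl(\frac{v^k(\beta-u)}{\beta^2+uv^k}\biggr)^2\Biggr)^{1/2},
\]
and define
\[
\lambda_2(d,r)=\theta_{d-r+2}\int_0^\infty x^{(d-r)/2}\,h_{r-1}\bigl(x^{d-r+1}\bigr)\,dx .
\]
This is positive and finite, by Proposition~\ref{prop:g} below.

\begin{theorem}\label{thm:main}
For all $d\ge r\ge2$ there is a $\delta>0$ such that, with $\xi=\log_{(r-1)}(n)$,
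\[
p_c([n]^d,r)=\Biggl(\frac{\lambda(d,r)}{\xi}-\frac{\lambda_2(d,r)\sqrt{\lambda(d,r)}}{\xi^{3/2}}+O\bigl(\xi^{-3/2-\delta}\bigr)\Biggr)^{d-r+1}.
\]
\end{theorem}

\begin{remark}\label{rem:HT}
Numerical integration gives $\lambda_2(2,2)\approx3.527$. This is half of the value $7.0545$ stated for the corresponding constant in the arXiv version of~\cite[Theorem~1.3]{HT}. We have not compared the two derivations line by line, and we use no result of~\cite{HT}. Our normalization does agree with theirs for the Frob\"ose model. There, the calculation of Section~\ref{se:local} formally gives $h(z)=(e^z-1)^{-1/2}$, and $\theta_2\int h=\pi\sqrt{2+\sqrt2}$ is the constant of~\cite[Theorem~1.2]{HT}.
\end{remark}

Section~\ref{se:outline} describes the proof, and Section~\ref{se:prelim} fixes notation. In Section~\ref{se:aux} we define an auxiliary growth process and state our main estimate for it, Theorem~\ref{thm:aux}. Its two halves are proved in Sections~\ref{se:local} and~\ref{se:clusters}. We deduce Theorem~\ref{thm:main} in Section~\ref{se:main} and close with two questions in Section~\ref{se:open}.

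\section{Outline of the Proof of Theorem~\ref{thm:main}}\label{se:outline}

\subsection{Two Dimensions}

Consider an infected rectangle with sides of order $1/p$. Each side advances until it meets a gap, meaning two consecutive lines without infected sites. The cost of avoiding all gaps accounts for the first term~\cite{Hol}.

Gravner and Holroyd~\cite{GH} saw that a gap need not be fatal, because a neighboring side may advance and uncover an infected site inside it. In one step, a side is blocked with probability of order $1$, and a blocked side is released with probability of order $p$. Alternating the two raises the growth rate per step by a factor $1+\Theta(\sqrt p)$. Hartarsky and Teixeira~\cite{HT} computed this factor as an eigenvalue of a Markov chain that records an empty frame around the rectangle. Such frames appear earlier in~\cite{HM}.

We use a chain of the same kind, whose state is a box together with its set $B$ of blocked sides. When a side $f$ is explored, $B$ can gain $f$ or lose a side adjacent to $f$. The eigenvector equation for these transitions is exactly the recurrence satisfied by matching polynomials. This gives the eigenvalue in every dimension.

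\subsection{Higher Dimensions}

As in~\cite{CC,CM,BBM}, the decisive event is the growth of a droplet of dimension $d-r+2$ that lies against $r-2$ infected walls. Two further arguments are needed to bound its probability from above.

First, the droplet may be far from a cube and may merge with other droplets. We replace $g_{r-1}$ by a tangent line. The cost of growth then depends only on the increase in perimeter and volume, and we obtain an explicit potential. This potential is strictly subadditive under merging and penalizes boxes that are far from cubes. It takes the place of Holroyd's variational principle and hierarchies~\cite{Hol}, although we still split the growth into disjointly occurring pieces as he does.

Second, the droplet is helped by infections farther from the walls, which are in turn helped from both sides. We break this circular dependence by cutting space parallel to the walls. The cuts are placed where the infection is not much larger than it is just beyond them. The help that crosses a cut is then paid for by an independent and much less likely event.

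The induction on $r$ follows the slicing method of Cerf and Cirillo~\cite{CC}. We can afford very thick slices, which removes the need for their path counting.

\section{Notation and Preliminaries}\label{se:prelim}

Fix $d\ge r\ge2$, and set
\[
m=d-r+2,\quad \ell=r-2,\quad k=r-1,\quad q=-\log(1-p),\quad L=q^{-1/(m-1)}.
\]
We assume that $p$ is small, and note that $p\le q\le1/L$. We write $g$, $h$, $\theta$, $\lambda$, $\lambda_2$ for $g_k$, $h_k$, $\theta_m$, $\lambda(d,r)$, $\lambda_2(d,r)$. Rounding is ignored where it is harmless. Distances are in the $\ell^1$ norm unless we say otherwise.

The constants $c,C>0$ and all implied constants depend only on $d$. The symbol $\plog$ stands for a quantity bounded by $(\log L)^C$. Fix $\eta>0$ small in terms of $d$, put $\eps=\eta/8$ and $\delta=\eps/3$, and write $\Ot(X)$ for $O(L^{C\eta}X)$.

We use two inequalities for increasing events. By Harris's Lemma~\cite{Har}, the probability that several such events all occur is at least the product of their probabilities. By the BK inequality~\cite{BK}, the probability that they occur with disjoint witnesses is at most that product.

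The letters $v=e^{-z}$, $u=1-v$, and $\beta=e^{-g(z)}$ always denote functions of $z$. The definition of $\beta_k$ says that
\begin{equation}\label{eq:beta}
(1-v^k)\beta^{-1}+uv^k\beta^{-2}=1 .
\end{equation}
Differentiating gives
\begin{equation}\label{eq:gprime}
-g'(z)=\frac{v^k\bigl(v+k(\beta-u)\bigr)}{\beta^2+uv^k}.
\end{equation}
The next proposition is proved in the Appendix.

\begin{proposition}\label{prop:g}
We have $g'<0<g''$ and $|h'|\le C(1+1/z)h$. For $z\le1$,
\[
g=\tfrac12\log(1/z)+O(1),\qquad -g'\asymp h^2\asymp z^{-1},\qquad g''\asymp z^{-2}.
\]
For $z\ge1$, each of $g$, $-g'$, $g''$, and $h^2$ has order $e^{-(k+1)z}$.
\end{proposition}

The second-order gain per step, for a cube of side $a$, will be
\[
H(a)=\theta\sqrt{qa^{m-2}}\;h\bigl(qa^{m-1}\bigr).
\]
Thus $H(a)\le Ca^{-1/2}$, with $H(a)\asymp a^{-1/2}$ for $a\le L$. For $a\le2L\log L$ we also have $|H'(a)|\le\plog\cdot H(a)/a$. Let
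\[
I=\bigl\{a\ge L^{1-\eta}:qa^{m-1}\le\eta\log L\bigr\}.
\]
Then
\begin{equation}\label{eq:ints}
\int_0^\infty g(qt^{m-1})\,dt=\lambda L,\quad \int_0^\infty H=\lambda_2\sqrt L,\quad \int_{(0,\infty)\setminus I}H\le\plog\cdot L^{1/2-\eta/2}.
\end{equation}

Let $\FF$ be the set of the $2m$ sides of a box in $\Z^m$. Write $f\sim f'$ if $f$ and $f'$ are neither equal nor opposite. This is the cocktail party graph. For $B\subseteq\FF$ and $\xx=(x_f)_{f\in\FF}$, let
\[
M_B(\xx)=\sum_{\mathcal M}(-1)^{|\mathcal M|}\prod_{f\in B\text{ not covered by }\mathcal M}x_f,
\]
where $\mathcal M$ runs over the matchings inside $B$. For $f\notin B$,
\begin{equation}\label{eq:match}
x_fM_B=M_{B\cup\{f\}}+\sum_{f'\in B,\ f'\sim f}M_{B\setminus\{f'\}} .
\end{equation}
The matching polynomial of a graph has only real roots. Deleting a vertex does not increase the largest root, and it strictly decreases it if the graph is connected~\cite[Chapter~6]{God}. Hence $M_B(\theta,\dots,\theta)>0$ for $B\ne\FF$, while $M_\FF(\theta,\dots,\theta)=0$.

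\section{Percolation in an Auxiliary Structure}\label{se:aux}

For a box $Q\subset\Z^m$, let $\phi(Q)$ be the sum of its side lengths, let $\bar Q=\phi(Q)/m$, and let $|Q|$ be its volume. If $Q\subseteq Q'$, then $s_f(Q,Q')$ is the distance by which the side $f$ has advanced, and $s(Q,Q')=\sum_fs_f(Q,Q')=\phi(Q')-\phi(Q)$.

\subsection{Local Growth}

Above each site of $\Z^m$ we place one \emph{strong cell} and $\ell$ \emph{weak cells}. Each cell is occupied independently with probability $p$. A cell outside $Q$ is \emph{within reach} of $Q$ if it is strong and at distance at most $2$ from $Q$, or weak and at distance $1$. To \emph{absorb} a cell or a box is to replace $Q$ by the smallest box that contains both.

For $S\subseteq R$, let $\LL(S,R)$ be the event that $S$ can be turned into $R$ by repeatedly absorbing occupied cells within reach. It is increasing and depends only on the cells above $R\setminus S$. Also, $\LL(S,R)\subseteq\LL(Q,R)$ whenever $S\subseteq Q\subseteq R$.

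A cell outside $Q$ lies \emph{beyond} one or more sides of $Q$. It is a \emph{corner cell} if it lies beyond at least two. The $t$th \emph{slice} of the side $f$ consists of the cells at distance $t$ beyond $f$ and beyond no other side. Let $z_f(Q)$ be $q$ times the number of sites in such a slice. A slice is \emph{occupied} if it has an occupied cell, and \emph{strong} if it has an occupied strong cell. These events have probabilities $1-v^k$ and $u$, evaluated at $z_f(Q)$.

\emph{Reading $f$ from $t$} has three possible outcomes. If slice $t$ is occupied, the reading \emph{reaches $t$}. If it is not, but slice $t+1$ is strong, the reading \emph{reaches $t+1$}. Otherwise $f$ has a \emph{gap at $t$}; this is the $L$-gap of~\cite{BBM}.

A \emph{line} is a pair $\alpha,\mu\ge0$ such that $\alpha-\mu z\le g(z)$ for all $z>0$. Given a line, put $\Lambda(Q)=\alpha\phi(Q)-\mu q|Q|$. For $Q\subseteq Q'$ we have $q(|Q'|-|Q|)\ge\sum_fs_fz_f(Q)$, and so
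\begin{equation}\label{eq:line}
\Lambda(Q')-\Lambda(Q)\le\sum_fs_f\bigl(\alpha-\mu z_f(Q)\bigr)\le\sum_fs_f\,g\bigl(z_f(Q)\bigr).
\end{equation}

\subsection{Clusters}

To dominate the bootstrap process, we use several layers of cells and allow boxes to merge. Let $Y\subset\Z^\ell$ be a box with sides at most $\log^7L$; it is a single point if $\ell=0$. Let $Y^+=Y+\{0,1\}^\ell$. The cells are now the elements of $\Z^m\times Y^+$, again occupied independently with probability $p$.

List $Y$ as $y^1,\dots,y^N$, in such a way that $y+e_j$ precedes $y$ whenever both lie in $Y$. In \emph{phase $i$}, the strong cell above $x$ is $(x,y^i)$, and the weak cells are the $(x,y^i+e_j)$.

\emph{Clusters} are sets of occupied cells. The box of a cluster is the smallest box that contains the sites of its cells. Clusters of phase $i$ are generated by four rules.
\begin{enumerate}[(C1)]
\item Two cells whose sites are at distance at most $2$ form a cluster.
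\item Two disjoint clusters whose boxes are at distance at most $2$ may be united.
\item An occupied cell within reach, in phase $i$, of the box of a cluster may be added to it.
\item A cluster of phase $i-1$ is a cluster of phase $i$.
\end{enumerate}
A box $R$ is \emph{spanned} if it is the box of a cluster. Let $P(R)$ be the probability of this event.

Absorbing a box $T$ at distance at most $2$ increases $\phi$ by at most $\phi(T)+2-m$. By induction, a cluster with box $R$ has at least
\[
n(R)=\max\bigl\{2,\lceil(\phi(R)+2-m)/2\rceil\bigr\}
\]
cells. A union bound therefore gives
\begin{equation}\label{eq:crude}
P(R)\le\bigl(C\phi(R)^{m-1}|Y^+|\,p\bigr)^{n(R)}.
\end{equation}

Here is our main estimate.

\begin{theorem}\label{thm:aux}
Let $\Theta_L=m\lambda L-m\lambda_2\sqrt L$.
\begin{enumerate}[(i)]
\item Every cube $R$ of side at least $L^2$ contains a cube $S$ such that, with probability at least $\exp(-\Theta_L-L^{1/2-\delta})$, all strong cells above $S$ are occupied and $\LL(S,R)$ holds.
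\item If $L\log L\le\bar R\le2L\log L$, then $P(R)\le\exp(-\Theta_L+L^{1/2-\delta})$.
\end{enumerate}
\end{theorem}

We finish this section with three simple lemmas. The first is a variant of~\cite[Lemma~6]{BBM}.

\begin{lemma}\label{le:gaps}
For a finite set $T$ of positions, the probability that the side $f$ of $Q$ has no gap at any $t\in T$ is at most $\exp\bigl(-|T|\,g(z_f(Q))\bigr)$.
\end{lemma}

\begin{proof}
Read $f$ from $\min T$. Reaching $\min T$ leaves $|T|-1$ conditions, and reaching $\min T+1$ leaves at least $|T|-2$. In either case they concern unread slices. By induction the probability is at most $(1-v^k)\beta^{|T|-1}+uv^k\beta^{|T|-2}$, which equals $\beta^{|T|}$ by~\eqref{eq:beta}.
\end{proof}

In a \emph{plain run} from $S$ to $R$, we start from $Q=S$ and repeatedly choose, by any fixed rule, a side $f$ with $s_f(Q,R)\ge2$. We read $f$ from $1$. If the reading reaches $j$, we advance $f$ by $j$ at \emph{cost} $j\,g(z_f(Q))$. The run fails at a gap, and it succeeds when no such side is left.

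\begin{lemma}\label{le:plain}
If every successful plain run has total cost at most $T$, then $\Prob(\LL(S,R))\ge p^{2m}e^{-T}$.
\end{lemma}

\begin{proof}
Each reading uses new cells. By~\eqref{eq:beta}, the exponential of the cost, taken to be $0$ on failure, has expectation $1$. So the run succeeds with probability at least $e^{-T}$. After that, it suffices that at most $2m$ further slices are strong.
\end{proof}

\begin{lemma}\label{le:greedy}
Let $A'\subset\Z^m\times Y^+$ be a finite set of occupied cells. There are sets $W_1\subseteq\dots\subseteq W_N\subset\Z^m$ with the following properties.
\begin{enumerate}[(a)]
\item $W_i$ is a union of spanned boxes at pairwise distance at least $3$.
\item The cells of $A'$ that are not above $W_i$ have sites at pairwise distance at least $3$. None of them is within reach of one of these boxes in phase $i$.
\item If $x\notin W_i$, then at most one of the cells $(x\pm e_j,y^i)$ and $(x,y^i+e_j)$ lies in $A'$ or above $W_i$.
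\end{enumerate}
\end{lemma}

\begin{proof}
Maintain a family of disjoint clusters, initially empty. For $i=1,\dots,N$, apply (C1)--(C3) in phase $i$, adding only unused cells, for as long as possible. Let $W_i$ be the union of the resulting boxes. Then (a) and (b) hold. A site with two neighbors in one box belongs to that box, so (c) follows from (a) and (b).
\end{proof}

\section{Proof of Theorem~\ref{thm:aux}(i)}\label{se:local}

In this section we estimate $\Prob(\LL(S,R))$ from both sides for boxes close to cubes. Call $a$ \emph{critical} if $a\ge L^{1-2\eta}$ and $qa^{m-1}\le2\eta\log L$. Fix a critical $a$, and evaluate $u,v,\beta,h$ at $z=qa^{m-1}$. A box is \emph{regular} if each of its side lengths is within $L^{-1/5}a$ of $a$. Put
\begin{gather*}
\chi=1+uv^k\beta^{-2},\qquad w=(1-v^\ell)\beta^{-2}+uv^\ell\beta^{-3},\\
\rho=\chi(\beta^{-2}+kw)+v^{k+1}w^2,\qquad \nu=qa^{m-2},\qquad \sigma=\sqrt{v^{k+1}\rho\nu}.
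\end{gather*}
By~\eqref{eq:beta}, $w=(\beta-u)/(v\beta^2)$. Then~\eqref{eq:gprime} gives $v^{k+1}\rho=\chi^2h^2$, that is,
\begin{equation}\label{eq:H}
H(a)=\theta\sigma/\chi .
\end{equation}
The quantities $u,v,\beta,\chi,w,\rho,L\nu,\sqrt L\sigma$ and their reciprocals are all $\Ot(1)$. Replacing $z$ by $z_f(Q)$, with $Q$ regular, multiplies $u,v,\beta,\chi,w$ by $1+\Ot(L^{-1/5})$.

For $B\subseteq\FF$, the \emph{frame} $E(Q,B)$ is the set of cells within reach of $Q$ that lie only beyond sides in $B$. If it is empty of occupied cells, we just say that it is empty. In that case each side in $B$ has a gap at $1$.

Fix $Q$, $B$, and a side $f\notin B$, and condition on $E(Q,B)$ being empty. For $f'\in B$ with $f'\sim f$, a corner cell has \emph{type} $(f',i,i')$ if it lies at distance $i$ beyond $f$, at distance $i'$ beyond $f'$, and beyond no other side. Read $f$ from $1$. The following events are the \emph{moves} from $(Q,B)$ to a new pair $(Q',B')$.
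\begin{enumerate}[(M1)]
\item The reading reaches $j\in\{1,2\}$. We get $Q'$ by advancing $f$ by $j$, we set $B'=B$, and $E(Q',B')$ is empty.
\item There is a gap at $1$. We set $Q'=Q$ and $B'=B\cup\{f\}$, and $E(Q',B')$ is empty.
\item The reading reaches $j$, and a cell $y$ of type $(f',i,i')$ with $i\le j$ is occupied. Either $y$ is strong and $i'=2$, in which case we set $j'=2$; or $i'=1$, and reading $f'$ from $2$ reaches $j'\in\{2,3\}$.
\item There is a gap at $1$, and a strong cell $y$ of type $(f',1,1)$ is occupied. Reading $f$ and $f'$ from $2$ reaches $j\in\{2,3\}$ and $j'\in\{2,3\}$, respectively.
\end{enumerate}
In (M3) and (M4) we get $Q'$ by advancing $f$ by $j$ and $f'$ by $j'$, and we set $B'=B\setminus\{f'\}$. We also require that $y$ is the only occupied corner cell of $Q$ in $Q'\cup E(Q',B')$. Here and below, a box stands for the cells above it.

Each move implies $\LL(Q,Q')$ and that $E(Q',B')$ is empty. It depends only on the cells in $Q'\cup E(Q',B')$, and this set contains $Q\cup E(Q,B)$. Distinct moves are disjoint events. Indeed, for a given outcome of the first reading, every candidate for $y$ lies in $Q'\cup E(Q',B')$ for every move with that outcome.

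Let $\tau=L^{-1/10}$. Fix $\xx$ with $|x_e-\theta|\le\tau$ for all $e\in\FF$ and $\sum_e(x_e-\theta)=0$. Define $\psi(\FF)=0$ and
\[
\psi(B)=\bigl(\sigma v^{-k-1}\bigr)^{|B|}M_B(\xx)\qquad(B\ne\FF).
\]
For $B\neq\FF$ we have $M_B(\xx)\asymp1$, so $\psi(B)$ is $L^{-|B|/2}$ up to a factor $L^{O(\eta)}$. Finally, let
\[
\Omega(Q,Q')=\exp\sum_{e\in\FF}s_e(Q,Q')\Bigl(g\bigl(z_e(Q)\bigr)-\frac{\sigma x_e}{\chi}\Bigr).
\]

\begin{lemma}\label{le:move}
If $Q$ is regular and $f\notin B$, then
\[
\sum_{\text{moves}}\Prob\bigl(\text{move}\mid E(Q,B)\text{ empty}\bigr)\,\Omega(Q,Q')\,\psi(B')=\bigl(1+\Ot(L^{-7/10})\bigr)\psi(B).
\]
\end{lemma}

\begin{proof}
The requirements that corner cells be unoccupied concern $O(a^{m-2})$ cells. They are independent of the slices and hold with probability $1-\Ot(1/L)$.

By~\eqref{eq:beta} at $z_f(Q)$, the weighted probabilities of reaching $1$ and $2$ sum to exactly $1$. Their mean is $\chi\bigl(1+\Ot(L^{-1/5})\bigr)$. So (M1) contributes
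\[
\bigl(1-\sigma x_f+\Ot(L^{-7/10})\bigr)\psi(B).
\]

We compute the other terms up to a factor $1+\Ot(L^{-1/5})$. Move (M2) contributes $v^{k+1}\psi(B\cup\{f\})$. Given a gap at $1$, slice $2$ is not strong. Reading from $2$ then reaches $2$ with probability $1-v^\ell$ and reaches $3$ with probability $uv^\ell$, so its total weight is $w$. In (M3) there are $j$ choices of $i$, and each type has about $\nu$ occupied strong cells and $\ell\nu$ occupied weak cells in expectation. So for each $f'$, move (M3) contributes $\chi\nu(\beta^{-2}+kw)\psi(B\setminus\{f'\})$. Move (M4) contributes $v^{k+1}\nu w^2\psi(B\setminus\{f'\})$.

Since $\sigma^2=v^{k+1}\rho\nu$, the recurrence~\eqref{eq:match} gives
\[
v^{k+1}\psi(B\cup\{f\})+\rho\nu\sum_{f'\in B,\ f'\sim f}\psi(B\setminus\{f'\})=\sigma x_f\,\psi(B)
\]
whenever $B\cup\{f\}\ne\FF$. If $B\cup\{f\}=\FF$, this holds with an error $O(\sigma|M_\FF(\xx)|)\psi(B)$. By symmetry, the partial derivatives of $M_\FF$ at $(\theta,\dots,\theta)$ are equal, so $M_\FF(\xx)=O(\tau^2)$. Adding the contributions proves the lemma.
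\end{proof}

\begin{proposition}\label{prop:sharp}
Let $S\subseteq R$ be regular, with $s=s(S,R)\le2L^{2/3}$. For any line and any sides $e,e'$,
\[
\log\Prob(\LL(S,R))\le\Lambda(S)-\Lambda(R)+H(a)\Bigl(s-\frac\tau\theta\,(s_e-s_{e'})\Bigr)+O(\log L).
\]
\end{proposition}

\begin{proof}
Consider pairs $(Q,B)$ with $S\subseteq Q\subseteq R$ in which every side in $B$ is \emph{unfinished}, meaning that $s_f(Q,R)>0$. Let
\[
\Pi(Q,B)=\Prob\bigl(\LL(Q,R)\mid E(Q,B)\text{ empty}\bigr).
\]
If $Q\ne R$ and $B$ contains all unfinished sides, then $\Pi(Q,B)=0$.

Suppose that every unfinished side has $s_f(Q,R)\ge4$, and that $f\notin B$ is unfinished. Condition on $E(Q,B)$ being empty. Let $Q\subseteq Q'\subseteq R$, and let $\mathcal T$ be an event that depends only on $Q'\cup E(Q',B')$ and implies that $E(Q',B')$ is empty. Since $\LL(Q',R)$ is increasing, $\LL(Q,R)\cap\mathcal T$ has probability at most $\Prob(\mathcal T)\Pi(Q',B')$. The moves are events of this kind. We now cover the event that no move occurs by further such events.

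Let $\YY$ be the set of occupied corner cells within $\ell^\infty$ distance $3$ of $Q$ that lie only beyond sides in $B\cup\{f\}$. Join two sides if a cell of $\YY$ lies beyond both. Let $\KK$ be the component of $f$, and let $\YY_\KK$ consist of the cells of $\YY$ beyond its sides. If $\YY_\KK=\emptyset$, then (M1) or (M2) occurs. Two cases remain.

\emph{Case 1: $\YY_\KK$ is a single cell $y$, which lies beyond exactly two sides $f,f'$.} As no move occurs, $y$ is a candidate in (M3) or (M4), and a reading from $2$ has failed. So there is an $f^*\in\{f,f'\}$ that has a gap at $2$, with $y$ at distance $1$ beyond it. Form $Q'$ by advancing $f^*$ by $1$ and the other side by $2$, and put $B'=(B\setminus\{f'\})\cup\{f^*\}$. Then $y\in Q'$, the frame $E(Q',B')$ is empty, and $|B'|=|B|$. The probability that such a $y$ is occupied is $\Ot(1/L)$.

\emph{Case 2: all other configurations.} Form $Q'$ by advancing each side in $\KK$ by $3$, and put $B'=B\setminus\KK$. Then $\YY_\KK\subseteq Q'$, and $E(Q',B')$ is empty because $\KK$ is a component. Give a cell beyond $i+1$ sides the rank $i$. The expected number of cells of rank $i$ in $\YY$ is $\Ot(L^{-i})$. With $j=|\KK|-1$, the set $\YY_\KK$ contains at most $2m$ cells whose total rank is at least $\max\{2,j\}$. The existence of such cells in $Q'$ has probability $\Ot(L^{-\max\{2,j\}})$, while $\psi(B')/\psi(B)=\Ot(L^{j/2})$.

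In both cases $\Omega(Q,Q')=\Ot(1)$. So these events add only $\Ot(1/L)\psi(B)$ to the sum in Lemma~\ref{le:move}. For $B\neq\FF$, define
\[
\Phi(Q,B)=\frac{\Pi(Q,B)}{\psi(B)}\exp\Bigl(\Lambda(R)-\Lambda(Q)-\frac\sigma\chi\sum_{f}x_fs_f(Q,R)\Bigr).
\]
By~\eqref{eq:line} and Lemma~\ref{le:move},
\[
\Phi(Q,B)\le\bigl(1+\Ot(L^{-7/10})\bigr)\max\Phi(Q',B').
\]
The maximum is over the pairs arising above with $B'\ne\FF$, since $\Pi(Q',\FF)=0$.

If instead some side has $1\le s_f(Q,R)\le3$, advance it to the boundary of $R$ and call the new box $Q'$. Then $\Pi(Q,B)\le\Pi(Q',\emptyset)$, and so $\Phi(Q,B)\le L^C\Phi(Q',\emptyset)$.

Iterate these inequalities, starting from $(S,\emptyset)$. The second kind is used at most $2m$ times. Each use of the first kind enlarges $Q$, or fixes $Q$ and enlarges $B$, so there are $O(L^{2/3})$ of them. We end with $\Phi=0$ or with $\Phi(R,\emptyset)=1$. Hence $\Phi(S,\emptyset)\le L^C$.

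If $e\ne e'$, take $x_e=\theta-\tau$, $x_{e'}=\theta+\tau$, and all other $x_f=\theta$. If $e=e'$, take all $x_f=\theta$. The result follows from~\eqref{eq:H}.
\end{proof}

\begin{proposition}\label{prop:step}
A cube $S$ of critical side $a$ is contained in a cube $R$ of side $a'=a+(1+o(1))L^{2/3}/m$ such that
\[
\log\Prob(\LL(S,R))\ge-m\int_a^{a'}\bigl(g(qt^{m-1})-H(t)\bigr)\,dt-\Ot(L^{1/10}).
\]
\end{proposition}

\begin{proof}
Take all $x_f=\theta$, and take as our line the tangent to $g$ at $z$. Suppose that $S\subseteq Q\subseteq Q'$, with $s(S,Q)=O(L^{2/3})$ and $s(Q,Q')=O(1)$. Then $z_f(Q)=z+\Ot(L^{-1/3})$, so the two ends of~\eqref{eq:line} differ by $\Ot(L^{-2/3})$.

Start at $(S,\emptyset)$ and make moves, always using the first side not in $B$. Abandon the run if no move occurs or if $B=\FF$. Stop as soon as $s(S,Q)\ge L^{2/3}$. After each move, the cells outside $Q\cup E(Q,B)$ are unexamined. A run has $O(L^{2/3})$ moves. By Lemma~\ref{le:move}, the product of the weights $\Omega$ and the final value of $\psi$, taken to be $0$ on abandoned runs, has expectation $1+o(1)$.

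There are $L^{O(1)}$ possible final boxes, and $\psi=O(1)$. So one of them, say $R_1$, has $s=s(S,R_1)=L^{2/3}+O(1)$ and
\[
\log\Prob(\LL(S,R_1))\ge\Lambda(S)-\Lambda(R_1)+H(a)s-\Ot(1).
\]
Comparing this with Proposition~\ref{prop:sharp}, we see that any two sides of $S$ have advanced by amounts that differ by $\Ot(L^{3/5})$. Hence there is a cube $R\supseteq R_1$ with $s(R_1,R)=\Ot(L^{3/5})$. Lemma~\ref{le:plain} gives
\[
\log\Prob(\LL(R_1,R))\ge\Lambda(R_1)-\Lambda(R)-\Ot(1).
\]
The two events are independent. To finish, note that
\[
\Lambda(R)-\Lambda(S)=m\int_a^{a'}(\alpha-\mu qt^{m-1})\,dt\le m\int_a^{a'}g(qt^{m-1})\,dt,
\]
and that $H(a)s=m\int_a^{a'}H-\Ot(L^{1/10})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aux}(i)]
Consider a plain run between cubes of sides $3\le a<b$ with a common corner, in which we always extend a shortest direction. Increasing a length from $t-1$ to $t$ costs at most $g(q(t-2)^{m-1})$. By Lemma~\ref{le:plain}, the larger cube is reached with probability at least
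\[
\exp\Bigl(-m\int_a^bg(qt^{m-1})\,dt-O(\log L)\Bigr).
\]
Occupy the strong cells above a cube of side $3$, and use this bound to reach side $L^{1-\eta}$. Apply Proposition~\ref{prop:step} while the side lies in $I$, which is at most $\plog\cdot L^{1/3}$ times. Then use the bound above again, to reach a cube of the same size as $R$. The stages are independent. Multiply their probabilities, apply~\eqref{eq:ints}, and translate the last cube to $R$.
\end{proof}

\section{Proof of Theorem~\ref{thm:aux}(ii)}\label{se:clusters}

\subsection{A Potential}

Let $z_1=qL^{(m-1)/3}$ and
\[
\tilde g(z)=\tfrac12g(z)+\tfrac12g(z+z_1).
\]
We use $\tilde g$ in place of $g$ so that~\eqref{eq:crude} can start our induction. The function $\tilde g$ is convex and at most $g$. So its tangent at $z=qa^{m-1}$ is a line, with
\[
\alpha(a)=\tilde g(z)-z\tilde g'(z)\qquad\text{and}\qquad\mu(a)=-\tilde g'(z).
\]
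Let $\Lambda_a$ be the corresponding function of boxes.

Define a measure $\omega$ on $(0,\infty)$ by $\omega(dt)=(m-1)z^2\tilde g''(z)\,t^{-m}dt$, where $z=qt^{m-1}$. Then $\omega([a,\infty))=q\mu(a)$ and $\int_a^\infty t^{m-1}\omega(dt)=\alpha(a)$. Put
\[
K(a)=(m-1)\int_0^at^m\,\omega(dt)\qquad\text{and}\qquad U(R)=K(\bar R)+\Lambda_{\bar R}(R).
\]
Equivalently, $U(R)=\int\Psi_R\,d\omega$, where
\[
\Psi_R(t)=\begin{cases}(m-1)t^m,&t\le\bar R,\\ t^{m-1}\phi(R)-|R|,&t>\bar R.\end{cases}
\]
Since $|R|\le\bar R^m$, we always have
\begin{equation}\label{eq:Psi}
\Psi_R(t)\ge(m-1)t^{m-1}\min\{t,\bar R\}.
\end{equation}

By Proposition~\ref{prop:g}, $c\min\{a,L\}\le K(a)\le Ca$. Fubini's theorem gives $K(\infty)=m\int_0^\infty\tilde g(qt^{m-1})\,dt$. Also, $\tilde g(qt^{m-1})\ge g(q(t+L^{1/3})^{m-1})$ and $K(\infty)-K(L\log L)\le1$. Therefore
\begin{equation}\label{eq:Ubig}
U(R)\ge K(\bar R)\ge m\lambda L-O(L^{1/3}\log L)\qquad\text{if }\bar R\ge L\log L.
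\end{equation}

\begin{lemma}\label{le:merge}
Let $S$ and $T$ be boxes at distance at most $2$, with $\bar T\le\bar S$. Let $R$ be the smallest box containing both. Then $U(R)\le U(S)+U(T)-K(\bar T)$.
\end{lemma}

\begin{proof}
For $t\le\bar T$ we have $\Psi_S+\Psi_T-\Psi_R=(m-1)t^m$, which integrates to $K(\bar T)$. It is enough to show that this expression is nonnegative for larger $t$.

For $t\le\bar R$ this follows from~\eqref{eq:Psi}, because $\bar R\le\bar S+\bar T$. For $t>\bar R$ we need
\[
t^{m-1}\bigl(\phi(S)+\phi(T)-\phi(R)\bigr)\ge|S|+|T|-|R|.
\]
The right side is at most $|S\cap T|$, and the left side is nonnegative. If $S\cap T\ne\emptyset$, then the left side equals $t^{m-1}\phi(S\cap T)$, which is at least $|S\cap T|$.
\end{proof}

From now on, let $a\in[L^{1/4},2L\log L]$, $z=qa^{m-1}$, and $\Delta=L^\eps\sqrt a$. Note that $\Delta H(a)\le CL^\eps$.

\begin{lemma}\label{le:increment}
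If $S\subseteq R$, $\bar R=a$, and $s(S,R)\le2\Delta$, then
\[
U(R)-U(S)\le\Lambda_a(R)-\Lambda_a(S)+1-\bigl(\bar S^m-|S|\bigr)\,\omega([\bar S,a]).
\]
\end{lemma}

\begin{proof}
By definition, the left side equals $\Lambda_a(R)-\Lambda_a(S)$ plus
\[
\int_{\bar S}^a\bigl((m-1)t^m-m\bar St^{m-1}+|S|\bigr)\,\omega(dt).
\]
On this interval, $(m-1)t^m-m\bar St^{m-1}+\bar S^m\le Ct^{m-2}\Delta^2$. The integral of this bound is $O(\Delta^3/a^2)$, which is at most $1$.
\end{proof}

\subsection{Growth by Small Steps}

A cluster is \emph{small} if its box has $\phi\le L^{1/8}$. Let $\GG_i(S,R)$ be the event that $S$ can be turned into $R$ by a sequence of steps that use disjoint sets of cells. Each step absorbs either an occupied cell within reach in phase $i$, or the box of a small cluster at distance at most $2$. Let $\GG(S,R)$ be the event that there are boxes $S=S_0\subseteq\dots\subseteq S_N=R$ for which the events $\GG_i(S_{i-1},S_i)$ occur disjointly.

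\begin{lemma}\label{le:growth}
Let $S\subseteq R$, with $\bar R\le a$ and $s=s(S,R)\le2\Delta$. Then
\begin{equation}\label{eq:rough}
\log\Prob(\GG(S,R))\le\Lambda_a(S)-\Lambda_a(R)+\plog\cdot\bigl(1+\Delta^2H(a)^2\bigr).
\end{equation}
If $a$ is critical and $S$ and $R$ are regular, then also
\begin{equation}\label{eq:fine}
\log\Prob(\GG(S,R))\le\Lambda_a(S)-\Lambda_a(R)+H(a)s+\plog .
\end{equation}
\end{lemma}

\begin{proof}
We have $N\le\plog$, and there are at most $e^{\plog}$ choices of $S_1,\dots,S_{N-1}$. By the BK inequality, it suffices to prove both bounds for a single event $\GG_i(S,R)$.

On its way from $S$ to $R$, the box \emph{crosses} each pair $(f,t)$ with $1\le t\le s_f$, at the step when side $f$ reaches or passes distance $t$ from $S$. For a set $F$ of such pairs, define $\LL^F$ in the same way as $\LL(S,R)$, except that the pairs in $F$ may be crossed for free.

\emph{Step 1: free crossings.} Write $\alpha=\alpha(a)$. We claim that
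\begin{equation}\label{eq:free}
\log\Prob(\LL^F)\le\Lambda_a(S)-\Lambda_a(R)+\alpha|F|+\plog\cdot\Delta^2H(a)^2 .
\end{equation}
If $(f,t)$ is crossed by absorbing a cell in a slice of $S$, then the side $f$ of $S$ has no gap at $t$. Different sides have disjoint slices. By Lemma~\ref{le:gaps} and~\eqref{eq:line}, the probability that there is no gap outside a given set $F'$ of pairs is at most
\[
\exp\bigl(\Lambda_a(S)-\Lambda_a(R)+\alpha|F'|\bigr).
\]
It remains to account for the corner cells of $S$ in $R$. There are $O(\Delta^2a^{m-2})$ of them, and they are independent of the slices. Absorbing one crosses at most two pairs, from a list of at most $2m$ pairs determined by the cell.

If $z\le1$, take a union bound over the corner cells used and the pairs they cross. This costs a factor $\exp(C\Delta^2qa^{m-2}e^{2\alpha})$, and $e^{2\alpha}\le C/z\le Ch(z)^2$.

If $z>1$, condition on the corner cells, and free the whole list of each occupied one. Averaging costs a factor $\exp\bigl(C\Delta^2qa^{m-2}(e^{2m\alpha}-1)\bigr)$, and $e^{2m\alpha}-1\le Czh(z)^2$. As $z\le\plog$, this proves~\eqref{eq:free}.

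In the regular case we argue differently. If $\LL^F$ holds and the slices of $S$ indexed by $F$ are all strong, then $\LL(S,R)$ holds. By Harris's Lemma,
\begin{equation}\label{eq:free2}
\Prob(\LL^F)\le L^{C\eta|F|}\,\Prob(\LL(S,R)),
\end{equation}
and Proposition~\ref{prop:sharp} bounds the last probability.

\emph{Step 2: small clusters.} In both~\eqref{eq:free} and~\eqref{eq:free2}, a free crossing costs a fixed factor $\zeta\geq1$, namely $e^\alpha$ or $L^{C\eta}$.

For each small cluster that enlarges the box, record its own box $T$ and the set $F_T$ of pairs crossed when it is absorbed. Then $T$ meets $R\setminus S$, and $|F_T|\le2n(T)$. The events that these boxes are spanned occur disjointly from each other and from $\LL^F$, where $F=\bigcup F_T$. By the BK inequality, summing over all possible records multiplies our bound for $F=\emptyset$ by at most $e^X$, where
\[
X=\sum_{(T,F_T)}P(T)\,\zeta^{2n(T)}.
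\]
There are at most $|R\setminus S|\,j^C$ pairs $(T,F_T)$ with $\phi(T)=j$. In view of~\eqref{eq:crude}, each contributes at most $(Cj^{m-1}|Y^+|p\zeta^2)^{n(T)}$.

For $\zeta=e^\alpha$ we have $p\zeta^2\le C\min\{a,L\}^{1-m}$. For $\zeta=L^{C\eta}$ we have $p\zeta^2=\Ot(L^{1-m})$. In either case $Cj^{m-1}|Y^+|p\zeta^2\le L^{-1/9}$ for all $j\le L^{1/8}$. The terms with $n(T)=2$ therefore dominate, and
\[
X\le C\Delta a^{m-1}\bigl(|Y^+|p\zeta^2\bigr)^2\le\plog .\qedhere
\]
\end{proof}

\subsection{The Induction}

Define
\[
V(a)=m\int_0^a\Bigl(\bigl(1+L^{2\eps}\mathbf 1_{t\notin I}\bigr)H(t)+L^{-\eps/2}t^{-1/2}\Bigr)\,dt .
\]
Then $V(1)\ge cL^{2\eps}$ and $V(a)\le CL^{2\eps}\sqrt a$. By~\eqref{eq:ints},
\[
V(2L\log L)\le m\lambda_2\sqrt L+\plog\cdot L^{1/2-\eps/2}.
\]
Together with~\eqref{eq:Ubig}, this shows that Theorem~\ref{thm:aux}(ii) follows from the next proposition.

\begin{proposition}
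If $\bar R\le2L\log L$, then $P(R)\le\exp\bigl(V(\bar R)-U(R)\bigr)$.
\end{proposition}

\begin{proof}
We use induction on $\phi=\phi(R)$. Put $a=\bar R$ and $z=qa^{m-1}$.

Suppose first that $a\le L^{1/4}$. By~\eqref{eq:crude} and Proposition~\ref{prop:g},
\begin{align*}
\log P(R)&\le\tfrac12\phi\log z+O(\phi\log\log L+\log L),\\
U(R)&\le-\tfrac14\phi\log(zz_1)+O(\phi).
\end{align*}
Since $z/z_1\le L^{-1/12}$, the sum of these is at most $C\log L\le V(a)$.

Now let $a>L^{1/4}$, and take a cluster with box $R$. Undo its construction one rule at a time. At each use of (C2), follow the part with the larger $\phi$. Ignore steps that do not change the box. Stop when $\phi$ has dropped by at least $\Delta$, or just before undoing a union of two clusters neither of which is small. As $L^{1/8}\le\Delta$, one of the following happens.
\begin{enumerate}[(A)]
\item There is a box $S$ with $\Delta\le s(S,R)\le2\Delta$ such that $\GG(S,R)$ and the event that $S$ is spanned occur disjointly.
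\item There are boxes $S$ and $T$ at distance at most $2$, with $L^{1/8}<\phi(T)\le\phi(S)<\phi$. The smallest box $R'$ containing them has $s(R',R)\le\Delta$. The event $\GG(R',R)$ and the events that $S$ and $T$ are spanned occur disjointly.
\end{enumerate}
There are $L^{O(1)}$ choices of these boxes. So it suffices to bound the probability of each choice by $\exp(V(a)-U(R)-\log^2L)$. We apply the BK inequality and the induction hypothesis.

In case (B), Lemmas~\ref{le:merge} and~\ref{le:increment} and~\eqref{eq:rough} bound the logarithm of the probability by
\[
V(a)-U(R)+V(\bar T)-K(\bar T)+\plog\cdot L^{2\eps}.
\]
This is small enough. Indeed, $K(\bar T)\ge c\min\{\bar T,L\}$, while $V(\bar T)\le CL^{2\eps}\bar T^{1/2}$ and $L^{1/8}/m\le\bar T\le2L\log L$.

In case (A), let $\mathcal E$ be the amount by which $\log\Prob(\GG(S,R))$ exceeds $\Lambda_a(S)-\Lambda_a(R)$. By Lemma~\ref{le:increment}, it is enough to show that
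\begin{equation}\label{eq:goal}
\mathcal E+1+\log^2L\le V(a)-V(\bar S)+\bigl(\bar S^m-|S|\bigr)\,\omega([\bar S,a]).
\end{equation}
The last term in the definition of $V$ contributes at least $L^{\eps/2}$ to the right side. This absorbs any term of size $\plog$. There are three possibilities.

If $[\bar S,a]$ does not meet $I$, then the first term in $V$ contributes at least $cL^{2\eps}\Delta H(a)$. By~\eqref{eq:rough}, $\mathcal E\le\plog\cdot(1+L^\eps\Delta H(a))$, so~\eqref{eq:goal} holds.

Otherwise $a$ is critical. If $S$ and $R$ are both regular, then~\eqref{eq:goal} follows from~\eqref{eq:fine}, because $H(a)\,s(S,R)\le m\int_{\bar S}^aH+1$.

If they are not both regular, then some side length of $S$ differs from $\bar S$ by at least $\frac12L^{-1/5}a$. Applying the AM--GM inequality to the other sides gives $\bar S^m-|S|\ge cL^{-2/5}\bar S^m$. Since $a$ is critical, the last term of~\eqref{eq:goal} is at least $L^{-2/5-C\eta}\Delta\ge L^{1/10-C\eta}$. By~\eqref{eq:rough}, $\mathcal E\le\plog\cdot L^{2\eps}$, so~\eqref{eq:goal} holds again.
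\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{se:main}

We return to the $r$-neighbor process in $\Z^d$. Put $\xi_L=\lambda L-\lambda_2\sqrt L$, so that $\Theta_L=m\xi_L$.

\subsection{The Lower Bound}

Let $Q\subset\Z^d$ be a box with sides at least $2$, and let $J\subseteq[d]$. Following~\cite{BBM,BBDM}, give a site $x\in Q$ the threshold
\[
r-\bigl|\{j\in J:x\text{ lies on a face of $Q$ orthogonal to }e_j\}\bigr|.
\]
A connected set $\Gamma\subseteq Q$ is \emph{filled} in $(Q,J)$ if it can be ordered so that each of its sites is in $A$ or has at least its threshold number of earlier neighbors in $\Gamma$. The \emph{diameter} of a set is the longest side of its bounding box. We use three observations.
\begin{enumerate}[(F1)]
\item A filled set of diameter at least $s$ contains one with diameter in $[s,2s]$. To see this, add the sites in order, and stop when a component first has diameter at least $s$. This is the argument of~\cite{AL,CC}.
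\item If $\Gamma\subseteq Q'\subseteq Q$, then $\Gamma$ is filled in $(Q',J)$. Directions in which $\Gamma$ touches no face of $Q$ may be removed from $J$.
\item Let $\Sigma$ be a \emph{slab} of $Q$, obtained by restricting coordinate $i$ to an interval of length at least $2$. Then each component of $\Gamma\cap\Sigma$ is filled in $(\Sigma,J\cup\{i\})$.
\end{enumerate}

\begin{lemma}\label{le:thin}
Suppose that $Q$ has sides at most $L^7$, and let $s\ge\log^2L$.
\begin{enumerate}[(a)]
\item If $|J\cup\{i\}|\le\ell$, then the probability that some filled set has length at least $s$ in direction $i$ is at most $e^{-cs}$.
\item If $|J|\le\ell$, then the probability that some filled set has diameter at least $s$ is at most $e^{-c\min\{s,L\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=15d$. In the two-neighbor closure of $j$ sites, every component has diameter at most $2j$. By the argument of (F1), a component of diameter at least $b$ therefore requires $b/2$ sites of $A$ in a cube of side $2b$. In a box with sides at most $L^7$, this has probability $O(L^{7d}p^{b/2})=o(1)$.

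In (a), the filled set crosses $\lfloor s/b\rfloor$ consecutive slabs of thickness $b$, and there are at most $L^7$ choices for the first of them. By (F3), each slab contains a filled set of diameter at least $b$. All thresholds in these slabs are at least $2$. So the slabs are crossed independently, each with probability $o(1)$.

In (b), we may assume that $s\le c_1L$ for a small constant $c_1$. By (F1) and (F2), we may pass to one of $L^{O(1)}$ boxes with sides at most $2s$, and cut it into slabs as before. A slab now has $O(s^{m-1})$ sites of threshold $1$, and all other thresholds are at least $2$. With probability at least $3/4$, no site of $A$ is within $\ell^\infty$ distance $b$ of a site of threshold $1$.

Suppose that this holds, and that the components of the two-neighbor closure in the slab have diameter less than $b$. Then this closure is not adjacent to a site of threshold $1$, so it contains every filled set. Hence each slab is crossed with probability at most $1/2$.
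\end{proof}

\begin{proposition}\label{prop:base}
Let $n_0=\exp(\xi_L-2L^{1/2-\delta})$. If $Q$ has sides in $[L^7,n_0]$ and $|J|\le\ell$, then with probability $1-o(1)$ no filled set has diameter at least $L^7$.
\end{proposition}

\begin{proof}
By (F1), it is enough to rule out a filled set $\Gamma$ with diameter in $[L^6,2L^6]$. Such a set lies in a cube $Q'\subseteq Q$ of side $3L^6$. If $\Gamma$ touches faces of $Q$ in fewer than $\ell$ directions of $J$, we apply (F2) and Lemma~\ref{le:thin}(a). This case has total probability $O(n_0^de^{-cL^6})=o(1)$.

Otherwise there are $O(n_0^m)$ choices for $Q'$. After a reflection, we write its sites as $(x,y)\in[3L^6]^m\times[3L^6]^\ell$, where $J$ consists of the last $\ell$ directions and $\Gamma$ meets each hyperplane $y_j=1$. We show that, for a given $Q'$, such a $\Gamma$ exists with probability at most $\exp(-\Theta_L+2L^{1/2-\delta})$. As $m\ge2$, this will suffice.

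By Lemma~\ref{le:thin}(a), we may assume that $y_j\le L^2$ on $\Gamma$ for all $j$. We may then assume that $\Gamma$ has length at least $L^6$ in the first direction.

\emph{Step 1: choosing cuts.} Let $K_0=\lceil\log^2L\rceil$ and $K_1=2K_0+1$. For $i\ge1$, let $t_j(i)$ be the least total side length of a family of cubes that covers $\Gamma\cap\{y_j=iK_1\}$. Call this hyperplane a \emph{cut}, of \emph{size} $t_j(i)$, if
\[
t_j(i')\ge t_j(i)/2\qquad\text{for all } i<i'\le i+K_0 .
\]
The integer $t_j(i)\le2L^6$ can be halved only $O(\log L)$ times before it vanishes. So any $K_0^2$ consecutive values of $i$ include a cut.

Consider a cut of size $t\ge1$, and the $K_0$ disjoint slabs $\Sigma=\{|y_j-i'K_1|\le K_0\}$ with $i<i'\le i+K_0$. Each component of $\Gamma\cap\Sigma$ that meets the middle of $\Sigma$ also meets its boundary. So $\Sigma$ contains disjoint filled sets, each of diameter at least $K_0$, whose diameters sum to at least $t/2$. By Lemma~\ref{le:thin}(b) and the BK inequality, this has probability at most
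\[
e^{-cL}+e^{-ct/4}\sum_{n\ge1}\Bigl(\sum_{s\ge K_0}e^{-cs/2}\Bigr)^n\le e^{-c'\min\{t,L\}}.
\]
Thus a cut of size $t$ implies an event $\mathcal D(j,i,t)$ that depends only on $A\cap\{y_j>iK_1\}$ and satisfies
\begin{equation}\label{eq:cut}
\Prob\bigl(\mathcal D(j,i,t)\bigr)\le\exp\bigl(-c\min\{t,L\}\log^2L\bigr).
\end{equation}
In particular, we may assume that every cut has size less than $L$.

The sites of $\Gamma$ on cuts then have at most $\ell L^3$ distinct first coordinates. So $\Gamma$ contains a path that avoids all cuts and has length at least $L^2$ in the first direction. This path lies in $\Z^m\times Y$, where $Y$ is a product of intervals, each running between consecutive cuts or from $1$ to the first cut. The sides of $Y$ are at most $\log^7L$. Let $t$ be the largest size of the $\ell$ cuts that bound $Y$ from above, with $t=0$ if $\ell=0$.

\emph{Step 2: finding a cluster.} The part of $\Gamma$ on these $\ell$ cuts projects into cubes in $\Z^m$, each of side at least $2$, whose total side length is $O(t)$. A cube is the two-neighbor closure of the $m$ edges at one of its corners. Place these edges in the layer $y^1$, to get a set $X$ of $O(t)$ cells. Apply Lemma~\ref{le:greedy} to
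\[
A'=X\cup\bigl(A\cap Q'\cap(\Z^m\times Y^+)\bigr).
\]
By part (c), the union of $W_1$ and the sites of $A'$ in layer $y^1$ is closed under the two-neighbor rule. By part (b), its sites outside $W_1$ are isolated. Hence $W_1$ contains all the cubes.

We claim that every $(x,y^i)\in\Gamma$ lies in $A'$ or above $W_i$. Take the first counterexample in the ordering of $\Gamma$. It has at least $r-|\{j:y^i_j=1\}|$ earlier neighbors, and at most $|\{j:y^i_j>1\}|$ of them have the form $(x,y^i-e_j)$. So at least $r-\ell=2$ of them have the form $(x\pm e_j,y^i)$ or $(x,y^i+e_j)$. Each of these either precedes our counterexample in $\Gamma\cap(\Z^m\times Y)$, in phase at most $i$, or lies on one of the $\ell$ cuts. In both cases it lies in $A'$ or above $W_i$. This contradicts Lemma~\ref{le:greedy}(c), and the claim follows.

By Lemma~\ref{le:greedy}(b), no two consecutive sites of our path lie off $W_N$. By part (a), all its sites above $W_N$ lie above the same box. So $A'$ spans a box with $\phi\ge L^2-2$. Each of the rules (C2) and (C3) at most doubles the larger value of $\phi$. Hence $A'$ also spans a box $R$ with $L\log L\le\bar R\le2L\log L$.

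\emph{Step 3: the union bound.} Fix $Y$, $t$, $X$, and $R$. For an increasing event, adding $X$ to $A$ raises the probability by a factor of at most $p^{-|X|}$. So $A'$ spans $R$ with probability at most $p^{-Ct}P(R)$.

If $t\ge1$, then an event $\mathcal D(j,i,t)$ also holds for one of the $\ell$ cuts. It is independent of $A\cap(\Z^m\times Y^+)$. There are $L^{O(1)}$ choices of $Y$ and $R$, and $L^{O(t)}$ choices of $X$. By~\eqref{eq:cut} and Theorem~\ref{thm:aux}(ii), the total probability is at most
\[
L^{C}\sum_{0\le t<L}e^{Ct\log L-ct\log^2L}\exp\bigl(-\Theta_L+L^{1/2-\delta}\bigr).
\]
The sum over $t$ is bounded. The events that we set aside have probability at most $e^{-cL\log^2L}$, so the required bound follows.
\end{proof}

\begin{proposition}\label{prop:lower}
If $\log_{(r-1)}(n)=\xi_L-3L^{1/2-\delta}$, then $A$ percolates in $[n]^d$ with probability $o(1)$.
\end{proposition}

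\begin{proof}
Put $b_0=L^7$, $b_{j+1}=n_j$, and $n_{j+1}=\exp\bigl(n_j/(10d\,b_j)\bigr)$. By induction, $n_j\ge b_j^2$.

We claim the following for $0\le j\le\ell$. If $Q$ has sides in $[b_j,n_j]$ and $|J|\le\ell-j$, then with probability $1-o(1)$ no filled set has diameter at least $b_j$. The case $j=0$ is Proposition~\ref{prop:base}.

Suppose that the claim holds for $j$, and consider a box as in the claim for $j+1$. A filled set of diameter at least $b_{j+1}$ contains one with diameter in $[n_j/2,n_j]$, which lies in a cube of side $n_j$. It crosses $n_j/(3b_j)$ consecutive slabs of thickness $b_j$ in that cube. By (F3) and the claim for $j$, the slabs are crossed independently, each with probability at most $1/2$. The total probability is at most
\[
d\,n_j\,n_{j+1}^d\,2^{-n_j/(3b_j)}=o(1),
\]
which proves the claim.

We have $\log\log n_1=\log n_0-O(\log L)$, and $\log\log n_{j+1}\ge\frac13\log n_j$ for $j\ge1$. Hence $\log_{(r-1)}(n_\ell)\ge\log n_0-O(\log L)$, and so $b_\ell\le n\le n_\ell$. If $A$ percolates, then $[n]^d$ is itself filled with $J=\emptyset$. Now apply the claim for $j=\ell$.
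\end{proof}

\subsection{The Upper Bound}

The induction here is of the type used in~\cite{HolMod,BBM,Uz}. For the boundary of the grid, we need one known result. By~\cite[Theorem~5]{BBM}, if $d'\ge r'\ge2$ and
\begin{equation}\label{eq:BBM}
p\ge\biggl(\frac{\lambda(d',r')+1}{\log_{(r'-1)}(n)}\biggr)^{d'-r'+1},
\end{equation}
then the $r'$-neighbor process percolates in $[n]^{d'}$ with probability $1-o(1)$.

\begin{proposition}\label{prop:upper}
If $\log_{(r-1)}(n)=\xi_L+3L^{1/2-\delta}$, then $A$ percolates in $[n]^d$ with probability $1-o(1)$.
\end{proposition}

\begin{proof}
A \emph{plate} with $i$ walls is a box $F\subset\Z^d$ of length $1$ in $i$ specified directions, together with a unit translate of $F$ in each of these directions. These translates are its \emph{walls}. The plate is \emph{fillable} if $F$ lies in the closure of its walls and the sites of $A$ within $\ell^\infty$ distance $1$ of $F$. This is an increasing event.

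Suppose that the walls of $F$ and a box $F'\subset F$ are infected. Then a slice of $F$ adjacent to a face of $F'$ is a plate with $i+1$ walls, all infected. So $F'$ grows as long as these slices are fillable. A plate is fillable if it is covered by fillable plates with the same wall directions. A plate with $\ell+1$ walls is fillable as soon as it meets $A$.

Let $\varphi_j(n)$ be the probability that a cubical plate of side $n$ with $\ell-j$ walls is not fillable. For $0\le j\le\ell$ we find $N_j$ such that
\begin{equation}\label{eq:phi}
\varphi_j(n)\le e^{-c\log^2n}\qquad\text{for all }n\ge N_j .
\end{equation}

Let $N_0=\exp(\xi_L+2L^{1/2-\delta})$. In a plate with $\ell$ walls, regard the sites as strong cells, and regard their neighbors opposite the walls as weak cells. An infected box can then absorb any occupied cell within reach. Put $b=(L\log n)^3$. For $n\ge N_0$, the plate contains $\lfloor n/b\rfloor^m$ disjoint cubes of side $b$. By Theorem~\ref{thm:aux}(i), one of them becomes infected with probability at least $1-e^{-\log^2n}$. It then fills the plate unless some $(m-1)$-dimensional cube of side $b$ in the plate misses $A$. This has probability at most $mn^me^{-qb^{m-1}}$. So~\eqref{eq:phi} holds for $j=0$.

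Assume~\eqref{eq:phi} for some $j<\ell$. Let $\pi_j$ be a lower bound on the probability that a cubical plate of side $N_j$ with $\ell-j-1$ walls is fillable. For $j\ge1$ we take $\pi_j=\exp(-N_j^{d+1})$, by putting the whole plate in $A$.

For $j=0$ we can take $\pi_0=\exp(-N_0L^C)$. To see this, build the cube from a single site by adding $O(N_0)$ nearly cubical slices. Each slice has $\ell$ walls and is fillable with probability at least $e^{-L^C}$. Indeed, either it has sides at most $L^3+1$ and we put all of it in $A$, or we put a cube of side $L^3$ in $A$ and let it grow as in the previous paragraph. Harris's Lemma gives the stated value of $\pi_0$.

Set $N_{j+1}=\pi_j^{-4}$, and let $n\ge N_{j+1}$. An infected cube of side $N_j$ grows to side $\sqrt n$ with probability at least $1-C\sum_{t\ge N_j}\varphi_j(t)\ge1/2$. By Harris's Lemma, a plate of side $\sqrt n$ with $\ell-j-1$ walls is fillable with probability at least $\pi_j/2$. A plate of side $n$ contains $\sqrt n/2$ such plates with disjoint neighborhoods. Once one of them is infected, it spreads to the whole plate, provided that all cubical plates of side $\sqrt n$ with one more wall are fillable. Hence
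\[
\varphi_{j+1}(n)\le e^{-n^{1/4}/4}+Cn^d\varphi_j(\sqrt n),
\]
which gives~\eqref{eq:phi} for $j+1$.

We have $\log\log N_1=\log N_0+O(\log L)$, and $\log\log N_{j+1}\le C\log N_j$ for $j\ge1$. So the $n$ in the statement satisfies $n-2\ge N_\ell$. With probability $1-o(1)$, the set $A\cap[n]^d$ therefore infects $\{2,\dots,n-1\}^d$.

Now treat the boundary faces in order of their codimension $i\ge1$. The interior of such a face has $i$ infected walls, so it runs the $(r-i)$-neighbor process on $[n-2]^{d-i}$. If $r-i\ge2$, then~\eqref{eq:BBM} holds with room to spare. If $r-i=1$, it is enough that the face meets $A$. If $r-i\le0$, there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\xi=\log_{(r-1)}(n)$. By Propositions~\ref{prop:lower} and~\ref{prop:upper}, the critical probability lies between the two values of $p$ defined by
\[
\xi=\lambda L-\lambda_2\sqrt L\pm3L^{1/2-\delta}.
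\]
Both satisfy
\[
\frac1L=\frac\lambda\xi-\frac{\lambda_2\sqrt\lambda}{\xi^{3/2}}+O\bigl(\xi^{-3/2-\delta}\bigr).
\]
Since $p^{1/(d-r+1)}=L^{-1}+O(L^{-2})$, the theorem follows.
\end{proof}

\section{Open Questions}\label{se:open}

Our exponent $\delta$ is very small. For the Frob\"ose model, the error in~\cite{HT} corresponds to any $\delta<1/6$. What is the order of the third term for the $r$-neighbor model, and does it depend on $d$ and $r$?

It would also be interesting to treat the modified model of~\cite{HolMod} in all dimensions. In the plane, Hartarsky~\cite{Hart} showed that its second term carries an extra logarithmic factor. In that model the analogue of $h$ has order $1/z$ near $0$, so the integral defining $\lambda_2$ diverges, and small droplets would need a finer analysis than the one given here.

\appendix
\section{}

\begin{proof}[Proof of Proposition~\ref{prop:g}]
Put $\gamma=1-\beta$. Equation~\eqref{eq:beta} is equivalent to
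\begin{equation}\label{eq:factor}
\gamma\,(\beta+v^k)=v^{k+1}.
\end{equation}
Let $t=v^k/\beta$ and
\[
W=\frac{\beta+v^k}{\gamma}=\frac{v^{k+1}}{\gamma^2}=v^{k-1}\Bigl(1+\frac1t\Bigr)^2 .
\]
Since $2\beta>1-v^k$, we have $1<W\le(1+1/t)^2$. Differentiating the logarithm of~\eqref{eq:factor} with respect to $z$ gives
\[
\frac{\beta'}{\gamma}=\frac{1+k+t}{1+t}\cdot\frac{W}{W-1},\qquad\text{and so}\qquad -g'=\frac{\beta'}{\beta}=\frac{1+k+t}{W-1}.
\]
In particular $\beta'>0$, so $g'<0$ and $t'<0$. The upper bound on $W$ gives
\[
\frac{\beta'}{\gamma}\ge\frac{(1+k+t)(1+t)}{1+2t}>\frac{k+1}2 .
\]
Hence $(\log W)'=2\beta'/\gamma-(k+1)>0$. In the formula for $-g'$, the numerator therefore has negative derivative and the denominator has positive derivative. Thus $g''>0$.

Near $z=0$, the definition of $\beta_k$ shows that $\beta/\sqrt z$ is an analytic function of $\sqrt z$, with value $1$ at $0$. It follows that $zh^2$ is also analytic in $\sqrt z$, with value $3/4$ at $0$.

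Near $v=0$, the function $\beta$ is analytic in $v$, with value $1$ at $0$. By~\eqref{eq:factor}, $g/v^{k+1}$ and $h^2/v^{k+1}$ are analytic in $v$, with values $1$ and $k+1$ at $0$.

Differentiating these expansions gives the stated estimates for small and for large $z$. For the remaining values of $z$, they follow from positivity and compactness.
\end{proof}

\end{document}
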